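\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Hbar}{\overline{\mathrm{Ham}}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\fix}{\mathrm{fix}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corol}[theo]{Corollary}
\newtheorem{claim}[theo]{Claim}

\title{Barcodes and spectral recurrence on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the area-preserving homeomorphisms of the two-sphere whose iterates return arbitrarily close to the identity in the spectral norm. They are exactly the maps of finite order and the irrational pseudo-rotations. For diffeomorphisms this answers a question of Alizadeh and Shelukhin. It also shows that no other Hamiltonian diffeomorphism of the sphere is recurrent in Hofer's metric.

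The proof finds bars of definite length in barcodes built from the iterates. It relies on the $C^0$ continuity of barcodes and on Le Calvez's transverse foliations.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

This paper is about the following question: when can the iterates of an area-preserving map of the sphere come back to the identity, if distance is measured by Floer theory? Our method comes from the work of Le Roux, Seyfaddini and Viterbo \cite{LSV}. They proved that the barcode of a Hamiltonian diffeomorphism of a surface is $C^0$ continuous, so that homeomorphisms have barcodes too. They then related these barcodes to dynamics through the fixed point index and transverse foliations, in order to tell conjugacy classes apart. We use the same combination of tools to keep the iterates of a single map away from the identity.

\subsection{Recurrence in the spectral norm}

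Equip $\Sph$ with an area form $\omega$ of total area $1$. The $C^0$ closure $\Hbar(\Sph)$ of the group $\Ham(\Sph)$ of Hamiltonian diffeomorphisms is the group of all homeomorphisms preserving area and orientation. The spectral norm $\gamma$, which we take with coefficients in $\Z/2$, is a conjugation invariant norm on $\Ham(\Sph)$ bounded above by Hofer's norm. By the work of Seyfaddini \cite{Sey}, it extends continuously to $\Hbar(\Sph)$. We call $\phi\in\Hbar(\Sph)$ \emph{$\gamma$-recurrent} if
$$\inf_{k\geq 1}\gamma(\phi^k)=0.$$

The study of this notion goes back to Polterovich \cite{Pol}, who asked whether the iterates of a non-trivial Hamiltonian diffeomorphism of a symplectically aspherical manifold stay away from the identity in Hofer's metric. The version for $\gamma$ was posed by \c{C}ineli, Ginzburg and G\"urel \cite{CGG}. Alizadeh and Shelukhin \cite{AS} recently answered both questions for surfaces of positive genus.

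On the sphere, rotations are $\gamma$-recurrent. Recall that an \emph{irrational pseudo-rotation} is an element of $\Hbar(\Sph)$ with exactly two periodic points. Two results were known, both for diffeomorphisms. Smooth irrational pseudo-rotations are $\gamma$-recurrent \cite{GG18}, and diffeomorphisms with positive topological entropy are not \cite{CGG}. Alizadeh and Shelukhin single out what remains as the last case of the problem in dimension two. They ask whether $\gamma(\phi^k)$ is bounded away from zero when $\phi\in\Ham(\Sph)$ has infinite order, zero entropy and at least three periodic points.

Our main result answers this question, and it does so for homeomorphisms, with no condition on the entropy.

\begin{theo}\label{theo:main}
A homeomorphism $\phi\in\Hbar(\Sph)$ is $\gamma$-recurrent if and only if it has finite order or is an irrational pseudo-rotation.
\end{theo}

\begin{corol}\label{cor:hofer}
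If $\phi\in\Ham(\Sph)$ has infinite order and at least three periodic points, then the Hofer norms of $\phi^k$, $k\geq1$, are bounded away from zero.
\end{corol}

We make three comments. First, we do not decide whether every smooth pseudo-rotation is recurrent in Hofer's metric.

Second, the proof does not use the two smooth results quoted above. The argument of \cite{CGG} passes through Katok's hyperbolic sets, and these have no analogue for homeomorphisms of positive entropy \cite{Rees}.

Third, following \cite{LSV}, call two elements of $\Hbar(\Sph)$ \emph{weakly conjugate} if no continuous conjugacy invariant with values in a Hausdorff space separates them. Each function $\phi\mapsto\gamma(\phi^k)$ is such an invariant, and it vanishes only when $\phi^k$ is the identity. Thus Theorem \ref{theo:main} implies that a homeomorphism weakly conjugate to an irrational pseudo-rotation is itself an irrational pseudo-rotation.

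\subsection{Two sources of long bars}

By an inequality of Kislev and Shelukhin \cite{KS}, a finite bar of length $a$ forces the spectral norm to be at least $a$. We will produce such bars in two ways. Throughout, a \emph{power} of a map is a positive iterate.

The first source is a robust form of chaos. A \emph{hyperbolic quadruple} of $f\in\Hbar(\Sph)$ is a set of four fixed points relative to which $f$ is isotopic to a pseudo-Anosov map.

\begin{theo}\label{theo:hyperbolic}
Suppose that $\phi\in\Hbar(\Sph)$ has a hyperbolic quadruple. Then there exist a power $f$ of $\phi$ and $a>0$ such that, for every $k\geq1$, the barcode of $f^k$ has a finite bar of length at least $a$.
\end{theo}

The proof is a $C^0$ version of the crossing energy arguments of \cite{GG14,CGG,CGG2}. Hyperbolicity is replaced by global shadowing \cite{Han} and by a count of fixed point indices, in the spirit of \cite{LSV}.

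The second source is shear. Choose two points of $\Sph$, to be called the \emph{poles}, and identify their complement with $\A=\R/\Z\times(0,1)$ so that $\omega=d\theta\wedge dy$. For $0<\eta<1/4$, let $\A_\eta=\{2\eta<y<1-2\eta\}$. A \emph{test disc} is a smooth closed disc $B\subset\A_\eta\cap\{|\theta|<1/10\}$, together with two disjoint closed discs $E_-,E_+$ in its interior. If $\psi\in\Hbar(\Sph)$ maps $B$ into $\A_\eta$, we lift $\psi|_B$ to a map $\tilde\psi:B\to\R\times(0,1)$ and set
$$w(\psi)=\min_{E_+}\,\theta\circ\tilde\psi-\max_{E_-}\,\theta\circ\tilde\psi .$$
This number does not depend on the lift. It measures how far $\psi$ winds $B$ around the annulus.

\begin{theo}\label{theo:winding}
For every $\eta$ and every test disc there exists $a>0$ with the following property. If $\psi\in\Hbar(\Sph)$ satisfies $\psi(B)\subset\A_\eta$ and $w(\psi)>3$, then $\gamma(\psi)\geq a/2$.
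\end{theo}

Here the long bar lies in the Lagrangian barcode of a commutator of $\psi$ with a Dehn twist. We use the familiar fact that a holomorphic strip of small area cannot cover a large region; see for instance \cite{Kh}. The point is to apply this fact twice, first on the sphere and then in the universal cover of $\A$. Unlike the approach of \cite{AS}, this needs no invariant or almost invariant circles.

\subsection{Transverse foliations and shear}

Our last result says that one of the two sources is always present.

\begin{theo}\label{theo:shear}
Let $\phi\in\Hbar(\Sph)$ have infinite order and at least three periodic points. Suppose that no power of $\phi$ has a hyperbolic quadruple. Then there exist a power $f$ of $\phi$, two fixed points of $f$ taken as poles, $\eta>0$ and a test disc $B$, such that $f^k(B)\subset\A_\eta$ for all $k$ and $w(f^k)\to+\infty$ as $k\to+\infty$.
\end{theo}

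The proof uses the forcing theory of Le Calvez and Tal \cite{LT1,LT2}. One step is a continuity property of rotation numbers. Such properties were proved by Franks and Handel \cite{FH} for smooth maps of zero entropy, and in \cite{LT2} for homeomorphisms without topological horseshoes. We need it under a different hypothesis, so we prove it, following the method of Le Calvez and Tal.

\subsection*{Organization of the paper}

Section \ref{sec:prelim} collects the facts we need on barcodes and the spectral norm. Theorems \ref{theo:hyperbolic}, \ref{theo:winding} and \ref{theo:shear} are proved in Sections \ref{sec:hyperbolic}, \ref{sec:winding} and \ref{sec:shear}, which are independent of each other. In Section \ref{sec:main} we treat pseudo-rotations and prove Theorem \ref{theo:main}.

\section{Preliminaries on barcodes and the spectral norm}\label{sec:prelim}

\subsection{The spectral norm}

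For $\psi\in\Ham(\Sph)$, the number $\gamma(\psi)$ is the infimum of $c([\Sph],H)+c([\Sph],\bar H)$ over all Hamiltonians $H$ generating $\psi$. Here $c$ is the spectral invariant and $\bar H$ generates the inverse isotopy. The continuous extension of $\gamma$ to $\Hbar(\Sph)$ has the following properties; see \cite{Sey}.
\begin{enumerate}
\item It is symmetric, subadditive, and invariant under conjugation in $\Hbar(\Sph)$. On $\Ham(\Sph)$ it is at most Hofer's norm.
\item If $\psi$ displaces a closed disc of area $A$, then $\gamma(\psi)\geq A$. In particular $\gamma$ vanishes only at the identity.
\item If $\psi$ is supported in the interior of a disc of area $A<1/2$, then $\gamma(\psi)\leq2A$.
\end{enumerate}

\subsection{Barcodes}

Let $\Lambda_0$ be the Novikov ring of formal sums $\sum T^{e_i}$ over $\Z/2$, where $e_i\geq0$ and only finitely many $e_i$ lie below any given bound. A finitely generated, free, $\Z/2$-graded complex $C$ over $\Lambda_0$ is a direct sum of complexes of two kinds:
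\begin{itemize}
\item a single generator with zero differential, which we call a \emph{singleton};
\item two generators $x,x'$ with $\partial x=T^bx'$, which we call a \emph{pair of length $b$}.
\end{itemize}
Let $\beta(C)$ be the largest length of a pair, or $0$ if there is none. We will use two Floer complexes.

For non-degenerate $\psi\in\Ham(\Sph)$, the complex $CF(\psi)$ is generated by the fixed points. Those of index $+1$ are even, and those of index $-1$ are odd. The differential counts Floer cylinders of index one, a cylinder of energy $E$ having weight $T^E$. There are exactly two singletons, and both are even. The lengths of the pairs are the lengths of the finite bars in the barcode of $\psi$ \cite{UZ}. They do not depend on the isotopy from the identity to $\psi$. We write $\beta(\psi)=\beta(CF(\psi))$.

An \emph{equator} is a smooth circle $L$ dividing $\Sph$ into two discs of equal area. If $\psi(L)$ is transverse to $L$, the complex $CF(L,\psi(L))$ is generated by the intersection points. Its differential counts holomorphic strips of index one, weighted by area. We may use the standard complex structure, since strips in a Riemann surface are automatically regular \cite{dSRS}. There are again exactly two singletons.

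Kislev and Shelukhin \cite{KS} prove that
\begin{equation}\label{eq:KS}
\beta(\psi)\leq\gamma(\psi),\qquad \beta\big(CF(L,\psi(L))\big)\leq\gamma(\psi).
\end{equation}
The second inequality combines their bound by the Lagrangian spectral norm with the fact that the latter is at most $\gamma$ \cite{LZ}.

By \cite{LSV}, the barcode, considered up to shift, extends continuously to the universal cover of $\Hbar(\Sph)$. Hence $\beta$ extends continuously to $\Hbar(\Sph)$, where it is still the length of the longest finite bar, and the inequality $\beta\leq\gamma$ persists.

The next lemma detects a long bar from the curves of small energy alone.

\begin{lemma}\label{lem:algebra}
Suppose that $\beta(C)<a$, and let $C'$ be a direct summand of the complex $C/T^aC$. Then $C'$ is a direct sum of singletons and of pairs of length less than $a$, over the ring $\Lambda_0/T^a$. In any such decomposition, $C'$ has at most as many singletons of each parity as $C$.
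\end{lemma}

\begin{proof}
The ring $R=\Lambda_0/T^a$ is local, and it is the endomorphism ring of a singleton. An endomorphism of a pair of length $b<a$ is given by $u,v\in R$ with $T^b(u-v)=0$. Then $u-v$ lies in the maximal ideal, so this endomorphism ring is local as well. The lemma now follows from the Krull--Schmidt--Azumaya theorem, applied to the decomposition of $C/T^aC$ inherited from $C$.
\end{proof}

\section{Hyperbolic quadruples and the proof of Theorem \ref{theo:hyperbolic}}\label{sec:hyperbolic}

Fix the round distance $d$ on $\Sph$. A \emph{$k$-periodic $\delta$-chain} of a map $f$ is a sequence $(x_j)_{j\in\Z/k}$ with $d(f(x_j),x_{j+1})<\delta$ for all $j$. These chains form an open subset of $(\Sph)^k$. The theorem rests on two lemmas, one topological and one analytic. In both, it is essential that the constants do not depend on $k$.

\begin{lemma}\label{lem:chains}
Suppose that $\phi$ has a hyperbolic quadruple. There exist a power $f$ of $\phi$ and $\delta>0$ with the following property. For every $k\geq1$, the space of $k$-periodic $\delta$-chains of $f$ has an open and closed subset $\cM_k$ such that the fixed points of $f^k$ whose orbits belong to $\cM_k$ have total index $-1$.
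\end{lemma}

Suppose that $\phi_1,\dots,\phi_k\in\Ham(\Sph)$ are $\delta/4$-close to $f$, and put $\psi=\phi_k\circ\dots\circ\phi_1$. A fixed point $x_0$ of $\psi$ determines a $k$-periodic $\delta$-chain of $f$ by the rule $x_j=\phi_j(x_{j-1})$.

\begin{lemma}\label{lem:crossing}
Given $f\in\Hbar(\Sph)$ and $\delta>0$, there exists $a>0$ with the following property. For every $k$ and all $\phi_1,\dots,\phi_k$ as above with $\psi$ non-degenerate, there are regular Floer data for $\psi$ such that the two ends of any Floer cylinder of energy less than $a$ determine chains in the same path component of the space of $k$-periodic $\delta$-chains.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{theo:hyperbolic}]
Take $f$, $\delta$ and $a$ from the two lemmas, and fix $k$. Choose $\phi_1,\dots,\phi_k$ very close to $f$, with $\psi$ non-degenerate. The fixed points of $\psi$ are then close to those of $f^k$, and their chains are close to orbits of $f$. Since $\cM_k$ is open and closed, and the index is stable under $C^0$ perturbation, the fixed points of $\psi$ whose chains lie in $\cM_k$ have total index $-1$.

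By Lemma \ref{lem:crossing}, these points span a direct summand $C'$ of $CF(\psi)/T^a$. Its Euler characteristic is $-1$. If $\beta(\psi)<a$, then Lemma \ref{lem:algebra} shows that $C'$ is a sum of pairs and of even singletons, so that its Euler characteristic is non-negative. Hence $\beta(\psi)\geq a$. Letting the $\phi_j$ tend to $f$, we obtain $\beta(f^k)\geq a$ from the $C^0$ continuity of barcodes.
\end{proof}

\subsection{Proof of Lemma \ref{lem:chains}}

Let $G$ be the group of isometries $x\mapsto\pm x+v$ of $\R^2$, with $v\in\Z^2$. We identify $\R^2/G$ with $\Sph$ by a homeomorphism taking the four cone points to the hyperbolic quadruple. Let $\pi:\R^2\to\Sph$ be the projection. It is a local homeomorphism outside $\frac12\Z^2$, where $G$ acts freely.

A pseudo-Anosov class of the four-punctured sphere which fixes the punctures is induced by a hyperbolic matrix in $SL(2,\Z)$; see \cite{FM}. We choose a power $f$ of $\phi$ whose matrix $A$ has trace greater than $6$. Then $A$ has more than four fixed points on $\R^2/\Z^2$. So there is $v\in\Z^2$ such that the unique fixed point $p$ of the affine map $A_v(x)=Ax+v$ is not in $\frac12\Z^2$. Lifting the isotopy from the linear model to $f$, we obtain a lift $F:\R^2\to\R^2$ of $f$ such that
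$$F-A_v\text{ is bounded},\qquad F=A_v\text{ on }\tfrac12\Z^2,\qquad FgF^{-1}=A_vgA_v^{-1}\text{ for }g\in G.$$

For $0\leq\kappa\leq1$, a \emph{$\kappa$-orbit} is a sequence $(\tilde x_j)_{j\in\Z}$ in $\R^2$ with $|F(\tilde x_j)-\tilde x_{j+1}|\leq\kappa$. It satisfies $\tilde x_{j+1}-p=A(\tilde x_j-p)+O(1)$. Projecting to the two eigendirections of $A$ shows that all bounded $\kappa$-orbits lie in one fixed ball. In particular, the union $K$ of the bounded orbits of $F$ is compact. It is disjoint from $\frac12\Z^2$, because $\{p\}$ is the only bounded orbit of $A_v$.

Let $N$ be a compact neighborhood of $K$ disjoint from $\frac12\Z^2$. By compactness we can fix $\kappa>0$ such that every bounded $\kappa$-orbit lies in $N$, and $\pi$ is injective on every closed ball of radius $\kappa$ centered in $N$. By compactness again, there is $\delta>0$ such that, for $\tilde x,\tilde x'\in N$,
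\begin{equation}\label{eq:gap}
\kappa/2\leq|F(\tilde x)-\tilde x'|\leq\kappa\quad\Longrightarrow\quad d\big(f(\pi(\tilde x)),\pi(\tilde x')\big)\geq\delta .
\end{equation}

Let $\cM_k$ be the set of $k$-periodic $\delta$-chains which are projections of $k$-periodic $\kappa$-orbits. It is closed in the space of chains because $N$ is compact. By \eqref{eq:gap}, the jumps of a $\kappa$-orbit projecting to a $\delta$-chain are smaller than $\kappa/2$. As $\pi$ is a local homeomorphism along $N$, it follows that $\cM_k$ is also open.

Let $X\subset\Fix(f^k)$ be the set of points whose orbits lie in $\cM_k$. A periodic $\kappa$-orbit projecting to a true orbit has no jumps, by the injectivity of $\pi$ on balls. Thus $X=\pi(\Fix(F^k))$. Moreover $\pi$ is injective on $\Fix(F^k)$. Indeed, suppose that $\tilde x$ and $g\tilde x$ are both fixed by $F^k$. Then $F^kgF^{-k}g^{-1}\in G$ fixes the point $g\tilde x\notin\frac12\Z^2$, so it is trivial. Hence $g$ commutes with $A_v^k$. It follows that $g$ fixes $p$, and so $g$ is the identity.

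The index of $X$ is therefore the total index of $F^k$ on the plane. Since $F^k-A_v^k$ is bounded, this is the sign of $\det(\mathrm{Id}-A^k)=2-\mathrm{tr}\,A^k$, which is negative. \qed

\subsection{Proof of Lemma \ref{lem:crossing}}

Choose a Hamiltonian isotopy from the identity to each $\phi_j$. Let $\lambda\geq1$ bound the Lipschitz constants of all maps in these isotopies and of their inverses, and put $\varsigma=\lambda^{-4}/4$. We generate $\psi$ by a Hamiltonian $H$ of period $k$. It vanishes for $t\in[j,j+1-\varsigma]$, and it runs through the isotopy to $\phi_{j+1}$ during $[j+1-\varsigma,j+1]$.

Take almost complex structures $J_t$ which are standard for $t\in[j,j+\frac12]$, and which are a small generic perturbation of the standard one at other times. Such data can be chosen regular. Below, $C$ denotes universal constants.

Let $u:\R\times\R/k\Z\to\Sph$ be a Floer cylinder of small energy $E$, and set $x_j(s)=u(s,j+\frac14)$. Fix $s$, and choose $s'\in[s,s+1]$ with
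$$\int_0^k|\partial_tu-X_H|^2(s',t)\,dt\leq CE .$$
The map $u$ is holomorphic on $\R\times[j,j+\frac12]$. The mean value inequality on discs of radius $\frac14$ gives $d(x_j(s),x_j(s'))\leq C\sqrt E$ for every $j$. By the Cauchy--Schwarz inequality, the path $u(s',\cdot)$ has length at most $C\sqrt E$ on each interval $[j,j+1-\varsigma]$.

On $[j+1-\varsigma,j+1]$, pull $u(s',\cdot)$ back by the isotopy to $\phi_{j+1}$. The resulting path has speed at most $\lambda|\partial_tu-X_H|$. Therefore
$$d\big(\phi_{j+1}(u(s',j+1-\varsigma)),\,u(s',j+1)\big)\leq C\lambda^2\sqrt{\varsigma E}\leq C\sqrt E .$$
Altogether, there is a point within $C\sqrt E$ of $x_j(s)$ whose image under $\phi_{j+1}$ is within $C\sqrt E$ of $x_{j+1}(s)$. If $\varpi$ is a modulus of continuity of $f$, this gives
$$d\big(f(x_j(s)),x_{j+1}(s)\big)\leq\varpi(C\sqrt E)+\delta/4+C\sqrt E .$$
The right-hand side is less than $\delta$ as soon as $E$ is less than a constant $a$ depending only on $\varpi$ and $\delta$. Then $s\mapsto(x_j(s))_j$ is a path of $\delta$-chains. As $s\to\pm\infty$, it converges to the chains of the two ends of $u$. \qed

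\section{Winding discs and the proof of Theorem \ref{theo:winding}}\label{sec:winding}

The hypotheses of the theorem are $C^0$ open, and $\gamma$ is $C^0$ continuous. We may therefore assume that $\psi$ is smooth. Let $\tau$ denote the deck transformation $(\theta,y)\mapsto(\theta+1,y)$ of $\tilde\A=\R\times(0,1)$.

\subsection{A commutator and an equator}

We first make some choices which do not depend on $\psi$. Let $Q\subset(\frac15,\frac45)\times(0,1)$ be a smooth closed disc of area $\frac12$, whose interior contains the segment $\{\frac12\}\times[\eta,1-\eta]$. Its boundary $L$ is an equator disjoint from $B$. Choose small closed discs $Q_-,Q_+$ around the two ends of this segment, lying in the interior of $Q$ and disjoint from $\overline{\A_\eta}$. Choose closed discs $D_0,D_1$ around the poles, disjoint from $Q\cup\overline{\A_\eta}$. Let $a$ be the smallest of the areas of
$$D_0,\ D_1,\ Q_-,\ Q_+,\ E_-,\ E_+ .$$
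Finally, let $g\in\Ham(\Sph)$ be a Dehn twist supported in a collar of $\partial B$ inside $B$, disjoint from $E_\pm$.

Put $h=\psi g\psi^{-1}$. Since $g$ preserves $L$, the curve $h(L)$ is the image of $L$ under the commutator $hg^{-1}$, and
$$\gamma(hg^{-1})\leq2\gamma(\psi).$$
Let $L_1$ be a $C^\infty$-small Hamiltonian perturbation of $h(L)$ which is transverse to $L$. By \eqref{eq:KS}, the theorem follows once we show that
\begin{equation}\label{eq:goal}
\beta\big(CF(L,L_1)\big)\geq a
\end{equation}
for all sufficiently small perturbations.

Lift $Q$ to a disc $\tilde Q\subset(0,1)\times(0,1)$, with boundary $\tilde L$ and subdiscs $\tilde Q_\pm$. Since $w(\psi)>3$, we can choose the lift $\tilde\psi$ so that
$$\tilde\psi(E_-)\subset\{\theta<0\},\qquad\tilde\psi(E_+)\subset\{\theta>2\}.$$
Let $\Delta=\tilde\psi(B)$, and let $\tilde h$ be the lift of $h$ supported in the disjoint discs $\tau^i\Delta$. Let $\tilde L_1$ be the lift of $L_1$ which is close to $\tilde h(\tilde L)$.

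Consider the six discs
\begin{equation}\label{eq:six}
\tilde Q_\pm,\qquad\tau\tilde Q_\pm,\qquad\tilde\psi(E_\pm).
\end{equation}
Each has area at least $a$, is fixed pointwise by $\tilde h$, and is disjoint from $\tilde L$ and $\tau\tilde L$. Hence they are disjoint from $\tilde L_1$ as well. Similarly, $D_0$ and $D_1$ are disjoint from $L\cup L_1$.

Let $\Sigma$ be the surface obtained from $\tilde\A$ by removing an interior point of each of the six discs. In the first four we remove the ends of the segments $\{\frac12\}\times[\eta,1-\eta]$ and $\{\frac32\}\times[\eta,1-\eta]$. We write $i(\cdot,\cdot)$ for the geometric intersection number in $\Sigma$.

\begin{claim}\label{cl:intersection}
We have $i(\tilde L_1,\tau\tilde L)\geq4$.
\end{claim}

\begin{proof}
Let $c=\partial\Delta$. We first check that $i(c,\tilde L)\geq2$. Both curves separate, so this number is even. Suppose that it is zero. The discs $\Delta$ and $\tilde Q$ contain two punctures each, and have no puncture in common, so they can be made disjoint by isotopies fixing the punctures. Then an arc in $\Delta$ joining its two punctures has algebraic intersection number zero with the segment $\{\frac12\}\times[\eta,1-\eta]$. But such an arc stays in the band $\{2\eta<y<1-2\eta\}$, and goes from $\{\theta<0\}$ to $\{\theta>2\}$. Its algebraic intersection number with the segment is thus $\pm1$, a contradiction. In the same way, $i(c,\tau\tilde L)\geq2$.

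For $i\neq0$ the disc $\tau^i\Delta$ contains no puncture. So $\tilde L_1$ is isotopic in $\Sigma$ to the image of $\tilde L$ under a Dehn twist about $c$. As $\tilde L$ and $\tau\tilde L$ are disjoint, the standard estimate for Dehn twists \cite[Proposition 3.4]{FM} gives
$$i(\tilde L_1,\tau\tilde L)=i(\tilde L,c)\,i(c,\tau\tilde L)\geq4.\qedhere$$
\end{proof}

\subsection{Strips of small area}

Let $C_\Sigma$ be the Floer complex of the curves $\tau\tilde L$ and $\tilde L_1$ in $\Sigma$. It is defined over $\Lambda_0$, using the area form and complex structure lifted from $\Sph$.

By Claim \ref{cl:intersection}, these curves are non-contractible and not isotopic. For such curves, de Silva, Robbin and Salamon \cite{dSRS} prove that the unweighted count of strips defines a complex over $\Z/2$, whose homology has dimension equal to the geometric intersection number.

The weights do not change this rank. Indeed, no non-zero power of one curve is freely homotopic to a power of the other. So every cylinder in $\Sigma$ with one boundary component on each curve has boundary loops of degree zero, and hence zero area. The area of a strip is therefore a difference of values of an action function at its two ends. Over the fraction field of $\Lambda_0$, the weights are removed by rescaling the generators. We conclude that \emph{$C_\Sigma$ has at least four singletons}.

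\begin{claim}\label{cl:summand}
The complex $C_\Sigma/T^a$ is a direct summand of $CF(L,L_1)/T^a$.
\end{claim}

\begin{proof}
The number of preimages of a point under a holomorphic strip, counted with multiplicity, is constant on each component of the complement of the two boundary curves. So a strip which meets a disc disjoint from these curves covers that disc entirely.

It follows that a strip for $(L,L_1)$ of area less than $a$ avoids $D_0$ and $D_1$. It therefore lifts to $\tilde\A$, with one side on $\tilde L_1$ and the other on some $\tau^j\tilde L$. Each point of $L\cap L_1$ has a unique lift to $\tilde L_1$, and this lift lies on $\tau^j\tilde L$ for a unique $j$. Thus $CF(L,L_1)/T^a$ is a direct sum of complexes indexed by $j$.

Consider the summand with $j=1$. Its generators are the points of $\tilde L_1\cap\tau\tilde L$. The lifted strips have area less than $a$, so they avoid the six discs \eqref{eq:six} and are strips in $\Sigma$. Conversely, every strip in $\Sigma$ projects to a strip in $\Sph$ with the same index and area. So this summand is $C_\Sigma/T^a$.
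\end{proof}

The complex $CF(L,L_1)$ has only two singletons, whereas $C_\Sigma/T^a$ has at least four. By Lemma \ref{lem:algebra}, this proves \eqref{eq:goal}, and hence Theorem \ref{theo:winding}. \qed

\section{Transverse foliations and the proof of Theorem \ref{theo:shear}}\label{sec:shear}

Throughout this section, $\phi$ satisfies the hypotheses of Theorem \ref{theo:shear}. We call a point \emph{bi-recurrent} if it is recurrent both in the future and in the past. Almost every point is bi-recurrent, and a point which is bi-recurrent for a map is bi-recurrent for its powers.

\subsection{Transverse trajectories}

We recall what we need from \cite{LC,LT1,LT2}. Let $I$ be an isotopy from the identity to $g\in\Hbar(\Sph)$. Denote by $\fix(I)$ the set of points fixed throughout $I$, and by $\dom(I)$ its complement. By \cite{BCL2}, $I$ can be deformed, relative to $\fix(I)$, into a \emph{maximal} isotopy. For a maximal isotopy, Le Calvez \cite{LC} constructs an oriented topological foliation of $\dom(I)$ such that every trajectory of $I$ in $\dom(I)$ is homotopic there, with fixed ends, to a path positively transverse to the foliation. There is no closed leaf, since $g$ would map one side of it strictly into itself.

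Concatenating these paths along the orbit of $z\in\dom(I)$ gives its \emph{transverse trajectory} $\sigma_z:\R\to\dom(I)$. Two transverse paths are \emph{equivalent} if they have lifts to the universal cover of $\dom(I)$ which meet the same leaves.

For the notion of \emph{transverse intersection} we refer to \cite{LT1}. It is determined by the equivalence classes of compact subpaths, and one can arrange within these classes that the two paths really meet at the parameters concerned. Two lifts which intersect transversally meet a common leaf, but they do not meet exactly the same leaves. We will use the following results.
\begin{itemize}
\item[(T1)] Every compact subpath of $\sigma_z$ is equivalent to a subpath of $\sigma_{z'}$, for all $z'$ close enough to $z$. In particular, if $z$ is bi-recurrent, such a subpath reappears in $\sigma_z$ infinitely often in both directions \cite[Lemma 17 and Corollary 18]{LT1}.
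\item[(T2)] If $z$ is bi-recurrent and $\sigma_z$ has no transverse self-intersection, then $\sigma_z$ is equivalent to the periodic path running around a simple transverse loop $\Gamma_z$. The leaves meeting $\Gamma_z$ form an open annulus $U_z$, and each meets $\Gamma_z$ once \cite[Proposition 2]{LT1}.
\item[(T3)] Suppose that a finite piece $\sigma$ of a transverse trajectory has a transverse self-intersection at $\sigma(s)=\sigma(t)$, with $s<t$. Then some power $g^r$ has a fixed point $z\in\dom(I)$ whose loop $I^r(z)$ is freely homotopic in $\dom(I)$ to $\sigma|_{[s,t]}$ \cite[Theorem M]{LT2}.
\end{itemize}

\begin{lemma}\label{lem:simple}
Let $g$ be a power of $\phi$, let $I$ be a maximal isotopy for $g$, and let $z\in\dom(I)$ be bi-recurrent. Then $\sigma_z$ has no transverse self-intersection. Moreover, for all bi-recurrent $z'$ close to $z$, we have $U_{z'}=U_z$, and $\Gamma_{z'}$ is homotopic to $\Gamma_z$ in this annulus.
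\end{lemma}

\begin{proof}
Suppose that a compact subpath of $\sigma_z$ has a transverse self-intersection at parameters $s_0<t_0$. By (T1), $\sigma_z$ contains three successive copies of this subpath. Let $s$ correspond to $s_0$ in the first copy, and $t$ to $t_0$ in the third. Then $\sigma_z$ has a transverse self-intersection at $(s,t)$, and we may assume that $\sigma_z(s)=\sigma_z(t)$. The transverse loop $\Gamma=\sigma_z|_{[s,t]}$ contains the second copy, so it has a transverse self-intersection itself.

Let $n_\Gamma$ be the winding number function of $\Gamma$. It is defined on $\Sph\setminus\Gamma$ up to an additive constant, and it is locally constant and bounded. We claim that it takes at least three values on $\fix(I)$.

Along a leaf, $n_\Gamma$ changes by one at each crossing with $\Gamma$, always in the same direction. So a leaf has finitely many crossings, and its $\alpha$- and $\omega$-limit sets are disjoint from $\Gamma$. By the Poincar\'e--Bendixson theorem, each of these connected sets meets $\fix(I)$. Hence the number of crossings of a leaf is a difference of two values of $n_\Gamma$ on $\fix(I)$.

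If the claim fails, all leaves meeting $\Gamma$ have the same number of crossings. Each crossing persists on nearby leaves, so no new one can appear. Thus a segment of leaf joining two crossings can be continued as one of its ends runs along $\Gamma$, for all time. It follows that two lifts of $\Gamma$ which meet a common leaf meet exactly the same leaves. This contradicts the transverse self-intersection, and proves the claim.

Choose $p_1,p_2,p_3\in\fix(I)$ at which $n_\Gamma$ takes three distinct values. In $\Sph\setminus\{p_1,p_2,p_3\}$, the loop $\Gamma$ is not homotopic to any power of a loop around a puncture. So it fills this pair of pants. By (T3), some power $g^r$ has a fixed point $p_4$ whose loop is homotopic to $\Gamma$. Relative to $\{p_1,\dots,p_4\}$, the map $g^r$ is isotopic to the point push along this loop, which is pseudo-Anosov by Kra's theorem \cite{Kra}. We have found a hyperbolic quadruple, contrary to our hypothesis.

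For the last statement, (T1) shows that $\sigma_{z'}$ meets every leaf of $U_z$. So $\Gamma_z$ is a transverse loop in the annulus $U_{z'}$. It must then cross every leaf of $U_{z'}$, and the statement follows.
\end{proof}

\subsection{Rotation numbers}

Let $f$ be a power of $\phi$. Take two of its fixed points as poles, and let $\tilde f$ be a lift of $f$ to $\tilde\A$. We call $z\in\A$ \emph{regular} if it is bi-recurrent, its orbit is relatively compact in $\A$, and the limit
$$\rho(z)=\lim_{n\to+\infty}\frac{\theta(\tilde f^n(\tilde z))-\theta(\tilde z)}{n}$$
exists for a lift $\tilde z$ of $z$. For any invariant probability measure with compact support in $\A$, almost every point is regular.

\begin{lemma}\label{lem:separation}
For every rational number $t$, there are disjoint $f$-invariant open sets $W^-(t),W^+(t)\subset\A$ which contain the regular points with $\rho<t$ and with $\rho>t$, respectively. In particular, $\rho$ is continuous on the set of regular points.
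\end{lemma}

\begin{proof}
Write $t=p/q$ with $q\geq1$. Choose a maximal isotopy $I$ for $g=f^q$ which fixes the poles and whose lift to $\tilde\A$ ends at $\tau^{-p}\tilde f^q$. For a bi-recurrent point $z\in\dom(I)$, let $\deg(z)\in\{-1,0,1\}$ be the degree in $\A$ of the simple loop $\Gamma_z$. By Lemma \ref{lem:simple}, this degree is locally constant on the set of bi-recurrent points. Let $V^\pm$ be the set of points of $\dom(I)$ near which all bi-recurrent points have degree $\pm1$. These two sets are open, disjoint and $g$-invariant.

Let $z$ be regular with $\rho(z)\neq t$, so that $z\in\dom(I)$. Consider times $n\to+\infty$ for which $g^n(z)\to z$. Close up the transverse path from $z$ to $g^n(z)$ by a short arc. On the one hand, the resulting loop has degree $n(q\rho(z)-p)+o(n)$ in $\A$. On the other hand, it lies in $U_z$ and, apart from the short arc, crosses the leaves positively. So it is homotopic to $m_n$ times $\Gamma_z$, with $m_n$ bounded below. Hence $\deg(z)$ is the sign of $\rho(z)-t$.

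The same holds at every point of the orbit of $z$. We can therefore take $W^\pm(t)=\bigcap_{i=0}^{q-1}f^{-i}(V^\pm)$.
\end{proof}

\begin{lemma}\label{lem:periodic}
There is a power $f$ of $\phi$, with two fixed points $x_0,x_1$ taken as poles, which has five fixed points in $\A$ with pairwise distinct rotation numbers.
\end{lemma}

\begin{proof}
Let $g$ be a power of $\phi$ with at least three fixed points. It is not the identity. Since the pure mapping class group of the three-punctured sphere is trivial, there is a maximal isotopy $I$ for $g$ fixing at least three points. Take a bi-recurrent point $z\in\dom(I)$. Each side of the transverse loop $\Gamma_z$ contains a point of $\fix(I)$. Take such points $x_0,x_1$ as poles, ordered so that $\Gamma_z$ has degree $1$, and use the lift of $g$ defined by $I$. A third point of $\fix(I)$ has rotation number $0$.

In the universal cover of $U_z$, choose a leaf crossed by the transverse path from $z$ to $g(z)$, strictly between its ends. Let $D\subset U_z$ be a small disc around $z$ whose lift lies on the left of this leaf. By (T1) and Lemma \ref{lem:simple}, if $D$ is small enough, the transverse trajectory of every bi-recurrent point of $D$ stays in $U_z$ and crosses this leaf during its first step. So each return to $D$ winds at least once around $\A$. Apply Birkhoff's theorem to the first return map of $D$, whose return time is integrable by Kac's lemma. We find a recurrent point whose rotation number, computed along its returns to $D$, lies in $(0,+\infty]$.

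We now use the Poincar\'e--Birkhoff theorem in the form of Franks and Le Calvez \cite{Fr}, \cite[Th\'eor\`eme 9.1]{LC}. For an area-preserving homeomorphism of $\A$ isotopic to the identity, every rational number strictly between the rotation numbers of two recurrent points is the rotation number of a periodic point. This gives five periodic points with distinct rotation numbers. We let $f$ be a power of $g$ which fixes all of them.
\end{proof}

\subsection{Finding shear away from the poles}

Given $f$ and two poles, let $\cO\subset\A$ be the set of points which have a neighborhood whose full orbit is relatively compact in $\A$. This set is open and invariant, and regular points are dense in it.

\begin{prop}\label{prop:shear}
For some power $f$ of $\phi$ and some pair of fixed points taken as poles, there is a point of $\cO$ every neighborhood of which contains two regular points with different rotation numbers.
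\end{prop}

Let us first see how this implies the theorem.

\begin{proof}[Proof of Theorem \ref{theo:shear}]
Let $B$ be a small smooth disc around the point given by the proposition. Its orbit lies in some $\A_\eta$. After a rotation of the coordinates we may assume that $B\subset\{|\theta|<1/10\}$. Choose regular points $z_-,z_+$ in the interior of $B$ and rational numbers $t_-,t_+$ with
$$\rho(z_-)<t_-<t_+<\rho(z_+).$$
Let $E_-\subset W^-(t_-)$ and $E_+\subset W^+(t_+)$ be small disjoint closed discs around $z_-$ and $z_+$, in the interior of $B$.

The closure $K_-$ of the orbit of $E_-$ is a compact invariant subset of $\A$. It is disjoint from the open set $W^+(t_-)$, so every regular point of $K_-$ has $\rho\leq t_-$. Hence the continuous displacement function $\theta\circ\tilde f-\theta$ has integral at most $t_-$ against every invariant probability measure on $K_-$. Its Birkhoff sums of length $k$ are therefore at most $kt_-+o(k)$, uniformly on $K_-$. In the same way they are at least $kt_+-o(k)$ on $E_+$. Thus $w(f^k)\geq k(t_+-t_-)-o(k)$.
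\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:shear}]
Suppose that the proposition is false. Then, for every power of $\phi$ and every pair of poles, $\rho$ is constant on the regular points of each component of $\cO$. Take $f$, $x_0$ and $x_1$ from Lemma \ref{lem:periodic}.

For $i=0,1$, let $Z_i$ be the set of points $z\in\Sph$ such that the orbit of every neighborhood of $z$ has $x_i$ in its closure. These sets are closed and invariant, and $Z_0\cup Z_1=\Sph\setminus\cO$.

To each fixed point $z\in\A$ we attach a minimal set $M(z)\subset\Sph\setminus\cO$, as follows. If $z\notin\cO$, put $M(z)=\{z\}$. If $z\in\cO$, its component $\cO_z$ is invariant, and we let $M(z)$ be a minimal subset of the boundary of $\cO_z$ in $\Sph$. In both cases there is $i(z)\in\{0,1\}$ with
$$M(z)\subset Z_{i(z)},\qquad x_{1-i(z)}\notin M(z).$$
Indeed, if $M(z)$ is a pole we take the index of that pole. Otherwise $M(z)$ contains no pole, and by minimality it lies in any $Z_i$ that it meets.

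Among our five fixed points there are two, say $z$ and $z'$, which have $i(z)=i(z')$ and are both inside or both outside $\cO$. By symmetry we may assume that $i(z)=i(z')=0$.

Fix an isotopy from the identity to $f$ in the plane $\Sph\setminus\{x_1\}$. It defines a linking number $\lk(\cdot,\cdot)$ on pairs of distinct fixed points in this plane, and this number is symmetric. If $x$ and $x_1$ are taken as poles, there is a lift for which every other fixed point $x'$ has rotation number $\lk(x,x')$. By the choice of the five points,
\begin{equation}\label{eq:distinct}
\lk(x_0,z)\neq\lk(x_0,z').
\end{equation}

\begin{claim}\label{cl:link}
We have $\lk(z',z)=\lk(z',x_0)$.
\end{claim}

Exchanging the roles of $z$ and $z'$ gives $\lk(z,z')=\lk(z,x_0)$ as well. Since $\lk$ is symmetric, this contradicts \eqref{eq:distinct}. So it remains only to prove the claim.

Take $z'$ and $x_1$ as new poles, and write $\A'$, $\cO'$ and $\rho'$ for the corresponding objects. The set $M(z)$ contains neither $x_1$ nor $z'$. It is thus a compact minimal subset of $\A'$, and it contains a point $m$ which is regular for the new poles. The fixed point $x_0$ is also regular for them. Since $m\in Z_0$, the points $m$ and $x_0$ do not have disjoint invariant neighborhoods. By Lemma \ref{lem:separation},
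$$\rho'(m)=\rho'(x_0)=\lk(z',x_0).$$

We finish by showing that $\rho'(m)=\rho'(z)=\lk(z',z)$. If $z\notin\cO$, then $m=z$. Otherwise both $z$ and $z'$ lie in $\cO$. Their components are different, by \eqref{eq:distinct} and our assumption. So the invariant set $\cO_z$ avoids the neighborhood $\cO_{z'}$ of $z'$. Each of its points also has a neighborhood whose orbit stays away from $x_1$. Therefore $\cO_z\subset\cO'$.

By our assumption, applied now to the new poles, $\rho'$ equals $\rho'(z)$ at all regular points of the connected set $\cO_z$. The point $m$ is a limit of such points. The continuity in Lemma \ref{lem:separation} gives $\rho'(m)=\rho'(z)$, which proves the claim.
\end{proof}

\section{Pseudo-rotations and the proof of Theorem \ref{theo:main}}\label{sec:main}

The one remaining ingredient is the following statement. For diffeomorphisms it is due to Ginzburg and G\"urel \cite{GG18}. Our proof conjugates a suitable iterate to a small perturbation of a rotation, an idea going back to Kwapisz \cite{Kw}; see also \cite{BCL1}. The conjugacy is only a homeomorphism, so we rely on the invariance of $\gamma$ under conjugation in $\Hbar(\Sph)$.

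\begin{prop}\label{prop:pseudo}
Every irrational pseudo-rotation $\phi\in\Hbar(\Sph)$ is $\gamma$-recurrent.
\end{prop}

\begin{proof}
Every element of $\Hbar(\Sph)$ has at least two fixed points, by Brouwer's plane translation theorem. So the two periodic points of $\phi$ are fixed, and we take them as poles.

We use two results of B\'eguin, Crovisier and Le Roux \cite{BCL1}. An area-preserving homeomorphism of $\A$, isotopic to the identity and without periodic points, has a single rotation number $\alpha$, which is irrational. Moreover, for every $n$ there is a proper line joining the two ends of $\A$ whose first $n$ iterates are pairwise disjoint, and are in the same cyclic order as the iterates of a meridian under the rotation by $\alpha$.

Fix $N\geq10$, and choose $k\geq1$ such that $k\alpha$ lies in $(\frac1{N+1},\frac1N)$ modulo $1$. Applying the second result to $g=\phi^k$, we get disjoint lines $\ell_i=g^i(\ell_0)$ for $0\leq i\leq N+1$. After a small perturbation of $\ell_0$ we may assume that they have zero area. Let $S_i$ be the closed sector from $\ell_i$ to $\ell_{i+1}$. It is a topological disc, and $S_{i+1}=g(S_i)$.

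The sectors $S_0,\dots,S_{N-1}$ have disjoint interiors, so their common area $\eps$ is at most $1/N$. The rest of the sphere is the sector $S'$ from $\ell_N$ to $\ell_0$. It is contained in $S_N$, so its area is at most $\eps$.

Let $R_\eps$ be the rotation $\theta\mapsto\theta+\eps$. By the Oxtoby--Ulam theorem \cite{OU}, there is an area- and orientation-preserving homeomorphism $h$ from $S_0$ to the round sector $\{0\leq\theta\leq\eps\}$ such that $hg=R_\eps h$ on $\ell_0$. Extend $h$ to $S_1,\dots,S_{N-1}$ by the same relation. Then extend it over $S'$, using the Oxtoby--Ulam theorem once more. We obtain $h\in\Hbar(\Sph)$ with $hg=R_\eps h$ on $S_0\cup\dots\cup S_{N-2}$.

Thus $R_\eps^{-1}hgh^{-1}$ is supported in a round sector of area at most $2\eps$, and hence in the interior of a disc of area $3\eps$. Since the Hofer norm of $R_\eps$ is at most $\eps$, we get
$$\gamma(\phi^k)=\gamma(hgh^{-1})\leq\eps+6\eps\leq7/N .$$
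As $N$ is arbitrary, $\phi$ is $\gamma$-recurrent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
Maps of finite order are clearly $\gamma$-recurrent, and irrational pseudo-rotations are $\gamma$-recurrent by Proposition \ref{prop:pseudo}. Suppose that $\phi$ is of neither kind. Then it has infinite order and at least three periodic points.

If some power of $\phi$ has a hyperbolic quadruple, we apply Theorem \ref{theo:hyperbolic} and the inequality $\beta\leq\gamma$. If not, we apply Theorems \ref{theo:shear} and \ref{theo:winding}. In both cases we obtain $q\geq1$ and $b>0$ such that $\gamma(\phi^{qk})\geq b$ for all large $k$. By subadditivity, $\gamma(\phi^k)\geq b/q$ for all large $k$. The finitely many remaining values $\gamma(\phi^k)$ are positive, because $\phi$ has infinite order. So $\phi$ is not $\gamma$-recurrent.
\end{proof}

Corollary \ref{cor:hofer} follows, since Hofer's norm dominates $\gamma$.

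\end{document}
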